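\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\uc}{uc}
\begin{document}

\title[Representations of Clifford Algebras and Ulrich Bundles]{Polynomial Bounds for Representations of Clifford Algebras and Ulrich Bundles on Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A representation of the Clifford algebra $C_f$ of a form $f$ of degree $d$ in $n$ variables is a square matrix of linear forms whose $d$-th power is $f$ times the identity. For fixed $n \geq 3$ and general $f$, the standard construction gives matrices whose size is at least exponential in $d^{n-2}$. We prove that, over any field, $C_f$ has a representation of dimension at most $d^{c(n)}$, where $c(n)$ depends only on $n$. Consequently every smooth hypersurface or complete intersection in a fixed projective space carries an Ulrich bundle whose rank is bounded by a polynomial in its degree. For general hypersurfaces of dimension at least two, this is optimal up to the value of the exponent.
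\end{abstract}
\maketitle

\section{Introduction}
Let $f(x_1,\ldots,x_n)$ be a form of degree $d$ over a field $k$. Its \emph{Clifford algebra} $C_f$ has generators $u_1,\ldots,u_n$, and its relations are the coefficients of the identity
\[
(x_1u_1+\cdots+x_nu_n)^d=f(x_1,\ldots,x_n).
\]
An $N$-dimensional representation of $C_f$ over $k$ is therefore an $N \times N$ matrix $M$ of linear forms with $M^d=fI_N$. We write $\mu(f)$ for the least $N\geq 1$ for which such a matrix exists. Our subject is the growth of $\mu(f)$ with $d$ when $n$ is fixed.

Suppose for the moment that $k=\mathbb{C}$ and that $f$ is nondegenerate. For $d=2$, the theory of spinors gives $\mu(f)=2^{\lfloor n/2\rfloor}$. In any degree, Van den Bergh \cite{vdB87} identified the $rd$-dimensional representations with the rank $r$ vector bundles on the hypersurface $w^d=f$ whose direct image on $\PP^{n-1}$ is trivial. These are now called \emph{Ulrich bundles}. For binary forms this gives $\mu(f)=d$. Coskun \cite{Co11} described the fine moduli spaces of all irreducible representations in the binary case, and proposed the study of ternary forms. Coskun, Kulkarni and Mustopa treated ternary cubics and quartics in \cite{CKM12a} and \cite{CKM12b}.

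That $\mu(f)$ is finite for every $f$ was proved by Backelin, Herzog and Sanders \cite{BHS88}. Herzog, Ulrich and Backelin \cite{HUB91} deduced that every complete intersection $X$ carries an Ulrich sheaf. The least rank of such a sheaf is the \emph{Ulrich complexity} $\uc(X)$ of Bl\"aser, Eisenbud and Schreyer \cite{BES17}, and the problem of finding it goes back to \cite{ES03}. The construction of \cite{BHS88} writes $f$ as a sum of $s$ products of linear forms and gives a representation of dimension $d^s$. For general $f$ one has
\[
s \geq \binom{d+n-1}{n-1}\Big/\big(d(n-1)+1\big),
\]
so that $s$ grows at least like $d^{n-2}$. Manivel \cite{Ma18} remarks that the exponential dependence on the number of monomials seems to be an intrinsic difficulty, and not an artefact of the proof.

The known lower bounds are much smaller. A count of parameters gives a power of $d$ (Proposition \ref{lower}), and a general surface in $\PP^3$ has an Ulrich bundle of rank two only when $d \leq 15$ \cite{Be00}. Recent work on lower bounds, such as \cite{LRT26} and \cite{DRV26}, concerns the growth in $n$ predicted by Buchweitz, Greuel and Schreyer \cite{BGS87}. In the other direction, Parameswaran and Pine \cite{PP24} state an extension theorem for cyclic covers, from which they derive Ulrich bundles of small rank on cyclic covers of the plane. Applied to hyperplanes, it would give $\mu(f) \leq d^{n-1}$ for nondegenerate complex forms. As stated, however, that theorem fails for every $d \geq 3$ (Remark \ref{extension}), so we do not regard this bound as established.

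We prove that the growth in $d$ is polynomial.

\begin{thm}\label{main}\textbf{(Main Theorem)}
For each $n$ there is a constant $c(n)$ such that every form $f$ of degree $d$ in $n$ variables, over any field $k$, satisfies
\[
\mu(f) \leq d^{\,c(n)}.
\]
If the characteristic of $k$ is $0$ or greater than $d$, one can take $c(n)=(n+4)\,140^{n-1}$.
\end{thm}

No genericity or smoothness is assumed, and the representation is defined over $k$ itself. For Ulrich sheaves we obtain the following.

\begin{thm}\label{main-ulrich}
Let $X \subset \PP^{n-1}$ be an integral complete intersection of positive dimension. Then $X$ carries an Ulrich sheaf of rank at most $(\deg X)^{c(n)-1}$, which is a vector bundle if $X$ is smooth. If $k$ is algebraically closed, $n \geq 4$, and $X$ is a general hypersurface of degree $d$, then
\[
\frac{d^{(n-3)/2}}{\sqrt{n!}} \;\leq\; \uc(X) \;\leq\; d^{\,c(n)-1}.
\]
\end{thm}

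Thus $\log\uc(X)$ has the exact order $\log d$ for general hypersurfaces of any fixed dimension at least two. The main step is an affine statement, in which a few more factors than the degree are allowed.

\begin{thm}\label{main-affine}
Let $m,e \geq 1$, and let the characteristic of $k$ be $0$ or greater than $e$. For every $h \in k[y_1,\ldots,y_m]$ of degree at most $e$, there is a positive integer $N \leq (24e)^{m+3}$ such that $hI_N$ is a product of $140e$ square matrices with entries of degree at most one.
\end{thm}

The point is that the number of factors is a \emph{constant} multiple of $e$. After homogenizing, we get small representations for all forms $l^{d-e}h$, where $l$ is linear and $h$ is an arbitrary form of degree $e=\lfloor d/140\rfloor$. Every form of degree $d$ is a sum of $140^{n-1}$ such forms. This number does not depend on $d$, so the tensor product construction of \cite{BHS88} now has polynomial size.

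To prove Theorem \ref{main-affine}, we write $1-h$ as an $e$-fold commutator of a differential operator with a multiplication operator. On a suitable finite-dimensional truncation, this identity still holds on a fixed proportion of the space. We then build a cyclic block matrix $T$, with entries of degree at most one, such that $1-T^e$ is equivalent to a diagonal matrix with entries $h$ and $1$. Being a polynomial in one matrix, $1-T^e$ can be factored. The idea of computing many copies of a function at linear cost per copy is that of Potechin's amortized Boolean branching programs \cite{Po17}. Computing with products of triangular matrices goes back to Ben-Or and Cleve \cite{BC92}, and closing a branching program into a cycle to Valiant \cite{Va79}. We use none of their results.

The dependence on $n$ remains open. Our exponent is at least exponential in $n$, while counting parameters only forces $c(n) \geq (n-1)/2$, and we gain nothing when $d$ is small. It is natural to ask whether $c(n)$ can be taken linear in $n$.

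\subsection*{Conventions and notation}
Unless we say otherwise, $k$ is an arbitrary field. In the proof of Theorem \ref{main} we may assume that $d \geq 2$ and $n\geq 2$, since $\mu(f)\leq d$ when $f$ is a product of linear forms.
\begin{itemize}
\item A matrix of polynomials is \emph{linear} if its entries are linear forms, and \emph{affine} if they have degree at most one.
\item $A^{\oplus b}$ is the block diagonal matrix with $b$ blocks equal to $A$. In a block matrix, a scalar stands for that multiple of the identity.
\item $\ad(A)(B)=AB-BA$. Hence $\ad(A)^e(B)=\sum_{j}(-1)^j\binom{e}{j}A^{e-j}BA^j$.
\item For a multi-index $\beta$ with $|\beta|=e$, the multinomial coefficient is denoted by $\binom{e}{\beta}$.
\end{itemize}

We will need a case of the Schwartz--Zippel lemma with multiplicities, due to Dvir, Kopparty, Saraf and Sudan \cite{DKSS13}.

\begin{lem}\label{grid}
Let $\Sigma \subset k$ have $q \geq 1$ elements, and let $F \in k[y_1,\ldots,y_m]$ be nonzero of degree at most $d$. Then $F$ has multiplicity at most $d/q$ at some point of $\Sigma^m$.
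\end{lem}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Put $y'=(y_1,\ldots,y_{m-1})$, and let $F_t(y')y_m^t$ be the leading term of $F$ as a polynomial in $y_m$. Since $\deg F_t \leq d-t$, there are a point $a' \in \Sigma^{m-1}$ and a monomial $\nu$ of degree at most $(d-t)/q$ that occurs in $F_t(a'+y')$. The coefficient of $\nu$ in $F(a'+y',y_m)$ is a polynomial of degree $t$ in $y_m$. It has multiplicity at most $t/q$ at some $a_m \in \Sigma$, and $(a',a_m)$ is the required point.
\end{proof}

\section{Preliminaries}
The first two parts of this section recall standard constructions. The third sets up the language for Section \ref{s:con}.

\subsection{The Clifford algebra and linear factorizations}
\begin{defn}
Let $f$ be a form of degree $d$. A \emph{linear factorization} of $f$ of size $N \geq 1$ is an identity $fI_N=A_1\cdots A_d$, where the $A_j$ are linear $N \times N$ matrices.
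\end{defn}

The next result is the construction of \cite{BHS88}, in the form in which we use it.

\begin{prop}\label{sum}
Let $f=f_1+\cdots+f_s$, where $f_i$ is a form of degree $d$ with a linear factorization of size $N_i$. Then $\mu(f) \leq d\prod_{i=1}^s (dN_i)$.
\end{prop}
\begin{proof}
We may assume that all $f_i$ are nonzero. If $f_iI=A_1\cdots A_d$, the $A_j$ are invertible over the field of rational functions, so every cyclic permutation of the product also equals $f_iI$. Let $V_i=\bigoplus_{j \in \ZZ/d}k^{N_i}$, and let $M_i$ map the $j$-th summand to the $(j-1)$-st by $A_j$. Then $M_i^d=f_iI$.

Let $k'=k(\zeta)$, where $\zeta$ is a root of the cyclotomic polynomial $\Phi_d$, and extend scalars to $k'$. Let $K_i$ act on the $j$-th summand of $V_i$ by $\zeta^j$. Then $K_i^d=1$ and $M_iK_i=\zeta K_iM_i$. On $V_1 \otimes \cdots \otimes V_s$ put
\[
X_i=K_1 \otimes \cdots \otimes K_{i-1} \otimes M_i \otimes 1 \otimes \cdots \otimes 1.
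\]
We have $X_i^d=f_iI$, and $X_iX_j=\zeta X_jX_i$ for $i<j$. For $0<j<d$, the Gaussian binomial coefficient $\binom{d}{j}_q$ is divisible by $\Phi_d(q)$ in $\ZZ[q]$. By the $q$-binomial theorem, $XY=\zeta YX$ therefore implies $(X+Y)^d=X^d+Y^d$. It follows that $(X_1+\cdots+X_s)^d=fI$. Restricting scalars to $k$ multiplies the dimension by $[k':k] \leq d$.
\end{proof}

\begin{lem}\label{homog}
Let $f$ be a form of degree $d$ and $l$ a nonzero linear form. Let $h$ be the restriction of $f$ to the affine hyperplane $l=1$. If $hI_N$ is a product of at most $d$ affine $N\times N$ matrices, then $f$ has a linear factorization of size $N$.
\end{lem}
\begin{proof}
Choose coordinates with $l=x_n$. After inserting identity matrices, we have $hI_N=A_1\cdots A_d$. The matrices $x_nA_j(x_1/x_n,\ldots,x_{n-1}/x_n)$ are linear, and their product is $fI_N$.
\end{proof}

\subsection{Ulrich sheaves}\label{ss:ulrich}
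Let $Y \subset \PP^{n-1}$ be a closed subscheme of pure dimension $m \geq 1$. A coherent $\OO_Y$-module $\FF$ with support $Y$ is \emph{Ulrich} if $H^i(\FF(-j))=0$ for all $i$ and all $1 \leq j \leq m$. Equivalently, over $\overline{k}$, its direct image under a finite linear projection $Y \to \PP^m$ is a trivial bundle (Proposition 2.1, \cite{ES03}). In particular $\FF$ is Cohen--Macaulay, and it is locally free when $Y$ is smooth. If $Y$ is integral, then $h^0(\FF)=\rk\FF\cdot\deg Y$. An Ulrich sheaf of rank $r$ on an integral hypersurface $f=0$ of degree $d$ is the cokernel of a linear $rd \times rd$ matrix with determinant $f^r$ (see \cite{Be00} and \cite{ES03}).

\begin{lem}\label{section}
\textup{(\cite{HUB91})} Let $\FF$ be an Ulrich sheaf on $Y$, with $\dim Y \geq 2$, and let $f$ be a form that vanishes on no component of $Y$. Then $Y \cap \{f=0\}$ carries an Ulrich sheaf $\GG$ with $h^0(\GG)=\mu(f)\,h^0(\FF)$.
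\end{lem}
\begin{proof}
Let $M^d=fI_N$ with $N=\mu(f)$. Multiplication by $f$ is injective on $\FF$, so there is an exact sequence
\[
0 \longrightarrow \FF(-1)^{\oplus N} \xrightarrow{\ M\ } \FF^{\oplus N} \longrightarrow \GG \longrightarrow 0.
\]
The sheaf $\GG$ is annihilated by $f$. Its support is all of $Y \cap \{f=0\}$, because $M$ is nilpotent at the points of this set. The long exact sequence of cohomology gives the required vanishing and the value of $h^0(\GG)$.
\end{proof}

\subsection{The length of a matrix}\label{ss:length}
Let $R$ be a commutative $k$-algebra and $\Lambda \subset R$ a subspace containing $1$. The main example is the space of polynomials of degree at most one in a polynomial ring. For a finite-dimensional $k$-vector space $V$, a \emph{matrix on $V$} is an element of $\End_k(V) \otimes R$. It is a \emph{$\Lambda$-matrix} if it lies in $\End_k(V) \otimes \Lambda$, and \emph{constant} if it lies in $\End_k(V)$.

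\begin{defn}
Let $\ell \geq 1$. A matrix on $V$ has \emph{length at most $\ell$} if it is a product of $\ell$ $\Lambda$-matrices on $V$.
\end{defn}

Since the identity is a $\Lambda$-matrix, we can always increase $\ell$. Length is subadditive on products, and it does not increase under multiplication by constant matrices. A direct sum of any number of matrices of length at most $\ell$ again has length at most $\ell$.

If $A=A_0+zA_1$ for a scalar $z$ and square matrices $A_0$ and $A_1$, which need not commute, then
\begin{equation}\label{double}
\begin{pmatrix} A&0\\0&A\end{pmatrix}
=\begin{pmatrix} A_0&-z\\A_1&1\end{pmatrix}
\begin{pmatrix} 1&z\\-A_1&A_0\end{pmatrix}.
\end{equation}
This identity lets us factor polynomials in one variable without extending $k$.

\begin{lem}\label{onevar}
Let $A$ be a $\Lambda$-matrix, let $a \geq 1$, and let $\varphi \in k[z]$ have degree at most $a$. If $b \geq a$ is a power of $2$, then $\varphi(A)^{\oplus b}$ has length at most $2a$.
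\end{lem}
\begin{proof}
We claim that if $P$ is a square matrix over $k[z]$ of degree at most $2^j$, then $P^{\oplus 2^j}$ is a product of $2^j$ affine matrices. This is trivial for $j=0$. For $j>0$, put $c=2^{j-1}$ and write $P=A_0+z^cA_1$ with $\deg A_i \leq c$. By \eqref{double}, $P \oplus P$ is a product of two matrices of degree at most $c$, and the claim follows by induction.

Let $2^j$ be the least power of $2$ with $2^j \geq a$. Then $2^j<2a$ and $2^j$ divides $b$. So $\varphi(z)I_b$ is a product of $2a$ affine matrices over $k[z]$, and we substitute $A$ for $z$.
\end{proof}

\section{Construction of the Affine Factorization}\label{s:con}
In this section we prove Theorem \ref{main-affine}. We keep $R$ and $\Lambda$ general, because a second choice of $\Lambda$ will be used in Section \ref{s:char}.

\begin{defn}\label{presentation}
Let $g \in R$ and $e \geq 1$. A \emph{commutator presentation} of $g$ of order $e$ consists of a nonzero finite-dimensional vector space $W$, and a $\Lambda$-matrix $D$, a constant matrix $H$ and a constant idempotent $\pi$ on $W$, such that
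\begin{enumerate}[(i)]
\item $D^{4e}=0$,
\item $\ad(D)^e(H)\,\pi=g\pi$,
\item $2\dim W \leq 5\rk\pi$.
\end{enumerate}
\end{defn}

A commutator has trace zero, so we cannot expect to have $\pi=1$. Condition (iii) is an adequate substitute, and it can be achieved on a small space.

\begin{prop}\label{weyl}
Let $m,e \geq 1$ and $\lambda_0,\ldots,\lambda_m \in \Lambda$. Suppose that
\[
g=\sum_{|\beta|=e}c_\beta\binom{e}{\beta}\lambda^\beta, \qquad c_\beta \in k.
\]
Then $g$ has a commutator presentation of order $e$ with $\dim W \leq 4e(24e)^m$.
\end{prop}
\begin{proof}
On $k[t_0,\ldots,t_m]$, consider the divided derivatives
\[
\partial^{(\beta)}t^\alpha=\binom{\alpha_0}{\beta_0}\cdots\binom{\alpha_m}{\beta_m}t^{\alpha-\beta}.
\]
Pascal's rule gives $\ad(t_i)(\partial^{(\beta)})=-\partial^{(\beta-\epsilon_i)}$, where $\epsilon_i$ is the $i$-th unit vector and the right side is zero if $\beta_i=0$. Let $\widetilde D$ be multiplication by $\sum_i\lambda_it_i$ on $R[t_0,\ldots,t_m]$, and let $\widetilde H=(-1)^e\sum_\beta c_\beta\partial^{(\beta)}$. The operators $\ad(t_i)$ commute, so the multinomial theorem gives
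\begin{equation}\label{identity}
\ad(\widetilde D)^e(\widetilde H)=g\cdot\mathrm{id}.
\end{equation}

Let $W_i$ be the space of forms of degree $i$ in $k[t_0,\ldots,t_m]$. Put $a=3me$ and
\[
W=\bigoplus_{i=a}^{a+4e-1}W_i, \qquad W'=\bigoplus_{i=a+e}^{a+3e-1}W_i.
\]
Let $\pi$ be the graded projection of $W$ onto $W'$. Define $D$ and $H$ on $W$ by applying $\widetilde D$ and $\widetilde H$ and discarding the components outside $W$. Then (i) is clear.

Let $v \in W_i \subset W'$ and $0 \leq j \leq e$. In computing $\widetilde D^{e-j}\widetilde H\widetilde D^jv$, the degree rises from $i$ to $i+j$, falls to $i+j-e$, and rises again to $i$. All these degrees lie between $a$ and $a+4e-1$. Hence nothing is discarded, and (ii) follows from \eqref{identity}.

The dimensions $\dim W_i=\binom{i+m}{m}$ increase with $i$, and for $i \geq a$ we have
\[
\frac{\dim W_{i+e}}{\dim W_i}=\prod_{j=1}^m\Big(1+\frac{e}{i+j}\Big) \leq \exp(1/3)<\frac32.
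\]
Divide the $4e$ summands of $W$ into four consecutive groups of $e$, with total dimensions $w_0,\ldots,w_3$. Then $w_0 \leq w_1$ and $2w_3 \leq 3w_2$. Therefore $2\dim W \leq 4w_1+5w_2 \leq 5\dim W'$, which is (iii). Finally,
\[
\dim W \leq 4e\binom{3me+4e+m}{m} \leq 4e\binom{8me}{m} \leq 4e(24e)^m,
\]
since $\binom{x}{m} \leq (3x/m)^m$.
\end{proof}

We now turn a commutator presentation into a factorization.

\begin{thm}\label{key}
Suppose that $g$ has a commutator presentation of order $e$ on $W$. Then $(1-g)I_N$ has length at most $140e$ for some positive integer $N \leq 16e^2\dim W$.
\end{thm}
\begin{proof}
Let $b$ be the least power of $2$ with $b \geq 4e$, so that $b<8e$. Put $U=1+D$. This is an invertible $\Lambda$-matrix with $\ad(U)=\ad(D)$. By (i), every power of $U$, positive or negative, is a polynomial in $D$ of degree less than $4e$. Lemma \ref{onevar} gives
\begin{equation}\label{powers}
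(U^i)^{\oplus b} \text{ has length at most } 8e \text{ for all } i \in \ZZ.
\end{equation}

\emph{Step 1: The commutator as a block of a product.} For $1 \leq j \leq e$, define $\Lambda$-matrices on $W$ and on $W \oplus W$ by
\[
H_j=(-1)^{j-1}\binom{e-1}{j-1}(UH-HU), \qquad G_j=\begin{pmatrix}U&H_j\\0&U\end{pmatrix}.
\]
Put $P_j=G_j\cdots G_1$ and $Q_j=G_e\cdots G_{j+1}$, with $Q_e=1$. Thus $Q_jP_j=P_e$. The diagonal blocks of $P_e$ are equal to $U^e$, and its upper right block is
\[
\sum_{j=1}^eU^{e-j}H_jU^{j-1}=\ad(U)^{e-1}(UH-HU)=\ad(D)^e(H).
\]
Let
\[
Z=\begin{pmatrix}0&0\\\pi&0\end{pmatrix}, \qquad
\Delta=\begin{pmatrix}1&0\\0&U^e\end{pmatrix}, \qquad
E=\begin{pmatrix}1-g\pi&0\\-\pi&1\end{pmatrix}.
\]
By (ii), we have
\begin{equation}\label{E}
1-P_eZ=\begin{pmatrix}1-g\pi&0\\-U^e\pi&1\end{pmatrix}=\Delta E\Delta^{-1}.
\end{equation}

\emph{Step 2: Closing the product into a cycle.} Let $V=\bigoplus_{j \in \ZZ/e}(W \oplus W)$, with the summands numbered $1,\ldots,e$. Let $T$ be the $\Lambda$-matrix on $V$ that maps the $(j-1)$-st summand to the $j$-th by $G_j$ for $2 \leq j \leq e$, and the $e$-th summand to the first by $G_1Z$. Going once around the cycle, we find
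\begin{equation}\label{cycle}
1-T^e=\bigoplus_{j=1}^e\,(1-P_jZQ_j).
\end{equation}
By Lemma \ref{onevar}, $(1-T^e)^{\oplus b}$ has length at most $2e$. Moreover, all the blocks in \eqref{cycle} are conjugate to the matrix in \eqref{E}, because
\begin{equation}\label{conj}
Q_j(1-P_jZQ_j)Q_j^{-1}=1-P_eZ.
\end{equation}

\emph{Step 3: Conjugating all blocks at once.} The matrix $Q_j$ has length at most $e$. It is block upper triangular, with both diagonal blocks equal to $U^{e-j}$. Hence
\[
Q_j^{-1}=\Gamma_j\,(JQ_jJ)\,\Gamma_j, \quad\text{where}\quad
\Gamma_j=\begin{pmatrix}U^{j-e}&0\\0&U^{j-e}\end{pmatrix}, \quad
J=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Together with \eqref{E} and \eqref{conj}, this gives for each $j$ a product of six factors
\[
E=\Delta^{-1}\cdot Q_j\cdot(1-P_jZQ_j)\cdot\Gamma_j\cdot(JQ_jJ)\cdot(\Gamma_j\Delta).
\]
Take the direct sum of these identities over $j$, and then the direct sum of $b$ copies of the result. The first, fourth and sixth factors now have length at most $8e$, by \eqref{powers}. The second and fifth have length at most $e$. The third is $(1-T^e)^{\oplus b}$, of length at most $2e$. Therefore $E^{\oplus eb}$ has length at most $28e$.

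\emph{Step 4: Filling the diagonal.} We have
\[
E\begin{pmatrix}1&0\\\pi&1\end{pmatrix}=1-g(\pi \oplus 0),
\]
so $(1-g(\pi \oplus 0))^{\oplus eb}$ has length at most $28e$. Up to now we have used only (i) and (ii). They remain true if $\pi$ is replaced by any constant idempotent whose image lies in that of $\pi$. Constant idempotents of equal rank are conjugate over $k$. It follows that $(1-g\rho)^{\oplus eb}$ has length at most $28e$ for every constant idempotent $\rho$ on $W \oplus W$ with $\rk\rho \leq \rk\pi$.

By (iii), the identity of $W \oplus W$ is a sum of five mutually orthogonal idempotents $\rho_1,\ldots,\rho_5$ of this kind. Then $\prod_i(1-g\rho_i)=(1-g)I$. So $(1-g)I_N$ has length at most $5\cdot 28e$, where $N=2eb\dim W \leq 16e^2\dim W$.
\end{proof}

\begin{cor}\label{combined}
For $g$ as in Proposition \ref{weyl}, the matrix $(1-g)I_N$ has length at most $140e$ for some positive integer $N \leq (24e)^{m+3}$.
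\end{cor}
\begin{proof}
This follows from Proposition \ref{weyl} and Theorem \ref{key}, because $64e^3 \leq (24e)^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-affine}]
Let $\Lambda$ be the span of $\lambda_0=1$ and $\lambda_i=y_i$ for $1\leq i\leq m$. The $\lambda^\beta$ with $|\beta|=e$ are exactly the monomials of degree at most $e$, and the coefficients $\binom{e}{\beta}$ are nonzero in $k$. So Corollary \ref{combined} applies to $g=1-h$.
\end{proof}

\section{The Dimension Problem}\label{s:dim}
We first prove the main theorem when the characteristic of $k$ is $0$ or greater than $d$. We then turn to Ulrich sheaves. Let $S_j$ denote the space of forms of degree $j$ in $x_1,\ldots,x_n$.

\begin{lem}\label{decomp}
Let the characteristic of $k$ be $0$ or greater than $d$, and let $0 \leq e \leq d$. Let $\Sigma \subset k$ have $q$ elements, where $q(e+1)>d$. For $a \in \Sigma^{n-1}$, put $l_a=x_n+\sum_{i<n}a_ix_i$. Then
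\[
S_d=\sum_{a \in \Sigma^{n-1}}l_a^{\,d-e}S_e.
\]
\end{lem}
\begin{proof}
Let $\phi$ be a linear functional on $S_d$ that vanishes on the right side. Consider the polynomial
\[
F(y_1,\ldots,y_{n-1})=\phi\Big(\big(x_n+\textstyle\sum_{i<n}y_ix_i\big)^d\Big),
\]
of degree at most $d$. For $a \in \Sigma^{n-1}$, we have
\[
F(a+y)=\sum_{j=0}^d\binom{d}{j}\phi\Big(l_a^{\,d-j}\big(\textstyle\sum_{i<n}y_ix_i\big)^j\Big),
\]
and the terms with $j \leq e$ vanish. So $F$ has multiplicity at least $e+1>d/q$ at every point of $\Sigma^{n-1}$, and $F=0$ by Lemma \ref{grid}. The coefficients of $F$ are the values of $\phi$ on the monomials, multiplied by nonzero multinomial coefficients. Hence $\phi=0$.
\end{proof}

\begin{thm}\label{main0}\textbf{(Main Theorem, first part)}
Let the characteristic of $k$ be $0$ or greater than $d$. Then every $f \in S_d$ satisfies $\mu(f) \leq d^{(n+4)140^{n-1}}$.
\end{thm}
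\begin{proof}
Put $e=\lfloor d/140\rfloor$ and $q=\min(140,d+1)$. Then $q(e+1)>d$, and $k$ has at least $q$ elements. By Lemma \ref{decomp},
\[
f=\sum_{i=1}^s l_i^{\,d-e}h_i, \qquad s \leq 140^{n-1},
\]
with nonzero $l_i \in S_1$ and with $h_i \in S_e$.

We claim that each summand has a linear factorization of size at most $d^{n+2}$. If $e=0$, it is a product of linear forms. If $e \geq 1$, its restriction to $l_i=1$ is a polynomial of degree at most $e$ in $n-1$ variables. Since $140e \leq d$, Theorem \ref{main-affine} and Lemma \ref{homog} give a linear factorization of size at most $(24e)^{n+2} \leq d^{n+2}$. Proposition \ref{sum} now gives $\mu(f) \leq d^{1+(n+3)s}$.
\end{proof}

The matching polynomial lower bound is the usual count of parameters.

\begin{prop}\label{lower}
Let $k$ be algebraically closed and $n \geq 3$. Let $f \in S_d$ be general, and let $X$ be the hypersurface $f=0$. Then
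\[
\mu(f) \;\geq\; d\cdot\uc(X) \;\geq\; \frac{d^{(n-1)/2}}{\sqrt{n!}}.
\]
\end{prop}
\begin{proof}
The first inequality is Lemma \ref{section} for $\FF=\OO_{\PP^{n-1}}$. If $X$ has an Ulrich sheaf of rank $r$, then $f^r$ is the determinant of a linear $rd \times rd$ matrix. These determinants form a family of dimension at most $n(rd)^2$, and the map $f \mapsto f^r$ has finite fibers. So for general $f$, the finitely many $r$ with $n(rd)^2<\dim S_d$ do not occur. It remains to note that $\dim S_d \geq d^{n-1}/(n-1)!$.
\end{proof}

The following argument uses only the statement of Theorem \ref{main}. It therefore applies to all fields once Section \ref{s:char} is complete.

\begin{proof}[Proof of Theorem \ref{main-ulrich}]
Let $X$ be defined by a regular sequence $f_1,\ldots,f_t$. Starting with the Ulrich sheaf $\OO_{\PP^{n-1}}$ and applying Lemma \ref{section} $t$ times, we obtain an Ulrich sheaf $\GG$ on $X$ with
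\[
\rk\GG\cdot\deg X=h^0(\GG)=\prod_i\mu(f_i) \leq \prod_i(\deg f_i)^{c(n)}=(\deg X)^{c(n)}.
\]
The lower bound is Proposition \ref{lower}.
\end{proof}

\begin{rem}
Let $M^d=fI_N$ with $N=\mu(f)$. The corresponding representation is irreducible, by minimality. For a divisor $t$ of $d$, let $w$ act on $\OO_{\PP^{n-1}}^{\oplus N}$ by $M^{d/t}$. This defines a sheaf with trivial direct image on the cyclic cover $w^t=f$. So every smooth cyclic cover of $\PP^{n-1}$, with $n \geq 2$, branched along a hypersurface of degree $d$ carries a vector bundle of rank at most $d^{c(n)}$ with trivial direct image.
\end{rem}

\begin{rem}\label{extension}
We justify the comment on \cite{PP24} made in the introduction. Let $k=\mathbb{C}$, and let $X \to Y$ be a cyclic cover of degree $d$ of smooth projective varieties, branched along $B \in |L^d|$. Suppose that $H^1(Y,L^j)=0$ for all $j$, and let $Y' \in |L|$ be smooth and transverse to $B$. The extension theorem, as stated in the introduction of \cite{PP24}, asserts the following. If the induced cover of $Y'$ has a bundle of rank $r$ with trivial direct image, then $X \to Y$ has one of rank $dr$.

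Fix $d \geq 3$. Let $Y \subset \PP^{n-1}$ be a general complete intersection surface defined by forms of degree greater than $d$. Let $L=\OO_Y(1)$ and $Y'=Y \cap \{x_1=0\}$. Let $B$ be defined by $f=l_1\cdots l_d+x_1h$, where the $l_i \in S_1$ and $h \in S_{d-1}$ are general. Then $B \cap Y'$ is reduced, and $B$ is smooth by Bertini's theorem. The cyclic $d \times d$ matrix with entries $l_1,\ldots,l_d$ defines a line bundle with trivial direct image on the cover of $Y'$. A bundle of rank $d$ on $X$ with trivial direct image would give a linear $d^2 \times d^2$ matrix $M$ with $M^d=fI$ on $Y$. Since no nonzero form of degree $d$ vanishes on $Y$, this would be an identity of polynomials. But $M$ depends on $nd^4$ parameters and $h$ on $\binom{n+d-2}{d-1}$, which is a contradiction for large $n$. We do not know whether the conclusion of the extension theorem holds when $Y$ is a projective space.
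\end{rem}

\section{Small Characteristic}\label{s:char}
In this section, $k$ is any field of characteristic $p>0$. Both Theorem \ref{main-affine} and Lemma \ref{decomp} used the nonvanishing of multinomial coefficients. We avoid the first use by enlarging $\Lambda$, and the second by replacing powers of linear forms with monomials. The constants will not depend on $p$.

Put $m=n-1$. Let $\Lambda \subset k[y_1,\ldots,y_m]$ be the span of the $2^m$ squarefree monomials $y_I=\prod_{i \in I}y_i$, for $I \subset \{1,\ldots,m\}$. Put $b=2^{2^m-m-1}$.

\begin{lem}\label{multilinear}
If $A$ is a $\Lambda$-matrix, then $A^{\oplus b}$ is a product of $b$ affine matrices.
\end{lem}
\begin{proof}
List the squarefree monomials of degree at least two as $\nu_1,\ldots,\nu_t$, in order of nondecreasing degree. Then $b=2^t$. Let $\Lambda_j$ be the span of $1,y_1,\ldots,y_m,\nu_1,\ldots,\nu_j$. If $y_i$ divides $\nu_j$, a $\Lambda_j$-matrix $A$ can be written as $A_0+y_iA_1$ with $\Lambda_{j-1}$-matrices $A_0$ and $A_1$. By \eqref{double}, $A \oplus A$ is a product of two $\Lambda_{j-1}$-matrices. By induction on $j$, $A^{\oplus 2^j}$ is a product of $2^j$ affine matrices.
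\end{proof}

\begin{prop}\label{affine-p}
Let $\delta \geq 1$, and let $h \in k[y_1,\ldots,y_m]$ have degree at most $\delta$. Then $hI_N$ is a product of $280b\delta$ affine matrices for some positive integer $N \leq b(48\delta)^{2^m+2}$.
\end{prop}
\begin{proof}
Let $e$ be obtained from the base $p$ expansion of $\delta$ by keeping the leading digit and replacing all the others by $p-1$. Then $\delta \leq e<2\delta$. Write $e=\sum_je_jp^j$ in base $p$.

Let $y^\alpha$ be a monomial of degree at most $\delta$, and write $\alpha_i=\sum_j\alpha_{ij}p^j$ in base $p$. By the choice of $e$, we have $\alpha_{ij} \leq e_j$. For $1 \leq c \leq e_j$, let $I(j,c)=\{i:\alpha_{ij} \geq c\}$. For each subset $I$, put
\[
\beta_{Ij}=\#\{c:1 \leq c \leq e_j,\ I(j,c)=I\}, \qquad \beta_I=\sum_j\beta_{Ij}p^j.
\]
Then $\prod_Iy_I^{\beta_I}=y^\alpha$, and $\sum_I\beta_{Ij}=e_j$ for every $j$. So the $\beta_I$ add up to $e$ without carries, and $\binom{e}{\beta} \neq 0$ in $k$ by Lucas' theorem.

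Hence Corollary \ref{combined} applies to $g=1-h$ and the $2^m$ elements $y_I$. It shows that $hI_{N'}$ is a product of $140e \leq 280\delta$ $\Lambda$-matrices, with $N' \leq (24e)^{2^m+2}$. We conclude by applying Lemma \ref{multilinear} to each factor.
\end{proof}

\begin{thm}\label{mainp}\textbf{(Main Theorem, second part)}
Put $\kappa=280bn^2$. Every form $f$ of degree $d$ in $n$ variables over $k$ satisfies $\mu(f) \leq d^{1+(2^n+3)(2\kappa)^n}$.
\end{thm}
\begin{proof}
By Proposition \ref{sum}, it is enough to write $f$ as a sum of at most $(2\kappa)^n$ forms that have linear factorizations of size at most $d^{2^n+2}$. If $d<\kappa$, we use the monomials of $f$.

Suppose that $u=\lfloor d/\kappa\rfloor \geq 1$, and put $\delta=nu$. Divide the exponents of each monomial of $f$ by $u$ with remainder, and collect the monomials with the same quotient. This gives
\[
f=\sum_\gamma x^{u\gamma}h_\gamma,
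\]
where $h_\gamma$ is a form of degree $d-u|\gamma| \leq \delta$. Since $0 \leq \gamma_i \leq d/u<2\kappa$, there are at most $(2\kappa)^n$ terms.

Fix $\gamma$, and choose $i$ such that $\gamma_i$ is maximal. The form $x_i^{u\gamma_i}h_\gamma$ has degree at least $d/n \geq 280b\delta$, and its restriction to $x_i=1$ has degree at most $\delta$. By Proposition \ref{affine-p} and Lemma \ref{homog}, it has a linear factorization of size at most $b(48\delta)^{2^m+2}$. This is at most $d^{2^n+2}$, because $b \leq d^{2^m}$ and $48\delta \leq d$. Multiplying by the remaining variables of $x^{u\gamma}$, viewed as scalar matrices, we get a linear factorization of $x^{u\gamma}h_\gamma$ of the same size.
\end{proof}

Theorems \ref{main0} and \ref{mainp} together prove Theorem \ref{main}.

\end{document}
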